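\documentclass[11pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{SA}{Standing Assumption}
\newtheorem*{TPL}{Tunnel Phenomena for Links}

\begin{document}

\title[The classification of link tunnels]
{Balanced position and the\\ classification of link tunnels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 57K10; Secondary 57K32}


\keywords{link, tunnel, Heegaard splitting, hyperbolic, 2-bridge, graphic}

\begin{abstract}
We classify the tunnels of all hyperbolic links of two components, and
more generally of all orientable hyperbolic $3$-manifolds of finite volume
with two cusps. Such a manifold has at most one tunnel up to isotopy, with
two families of exceptions: the exteriors of $2$-bridge links, and the
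exteriors of knots in a solid torus obtained by closing up a rational
tangle. Each exception has exactly two tunnels. It follows that the slope
and binary invariants of Cho and McCullough, which classify tunnels, also
classify the hyperbolic tunnel number $1$ links themselves. The final
section lists all possibilities for the set of tunnels of such a link.
\end{abstract}

\maketitle

\section*{Introduction}
\label{sec:intro}

A tunnel of a knot or link is an arc in its exterior whose complement is a
genus-$2$ handlebody. Equivalently, it is a genus-$2$ Heegaard splitting
of the exterior that has the whole boundary on one side. A link with a
tunnel has at most two components, and in this paper the word ``link''
will mean a link of exactly two components.

S. Cho and D. McCullough~\cite{CMtree} parameterized all tunnels of all
knots and links in $S^3$ by finite sequences of slope and binary
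invariants. To turn this into a classification of the knots and links
themselves, one must know when two tunnels belong to the same knot or
link. For knots, they listed seven known possibilities for the set of
tunnels at the end of~\cite{CMiterated}, and suggested that the behavior
of tunnels should be tightly restricted.

For links, the answer has been known only in special cases. C. Adams and
A. Reid~\cite{Adams-Reid} and M. Kuhn~\cite{Kuhn} proved that a $2$-bridge
link has only its upper and lower tunnels. (The corresponding result for
$2$-bridge knots is due to T. Kobayashi~\cite{Kobayashi}.) A tunnel of
high Hempel distance is unique, by work of M. Scharlemann and
M. Tomova~\cite{Scharlemann-Tomova}. M. Eudave-Mu\~noz and
Y. Uchida~\cite{EM-Uchida} determined which non-hyperbolic links have
tunnels, and Adams~\cite{Adams95} showed that the tunnels of a hyperbolic
link are geodesics of bounded length. Recently
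A. Elzenaar~\cite{Elzenaar} parameterized the tunnel number $1$ links in
arbitrary closed $3$-manifolds, with each link appearing more than once.

In this paper we determine the tunnels of every hyperbolic link in every
closed orientable $3$-manifold. A hyperbolic link exterior that has a
tunnel has \emph{exactly one} up to isotopy, unless it is the exterior of
a $2$-bridge link, or the exterior of a knot in a solid torus obtained by
closing up a rational tangle. In those cases it has \emph{exactly two}.
This is Theorem~\ref{thm:main}. In the second family the two tunnels are
interchanged by a symmetry. So unless its exterior is that of a $2$-bridge
link, a hyperbolic tunnel number $1$ link in $S^3$ has just one sequence
of slope and binary invariants, and that sequence is a complete invariant
of the link.

The earlier work closest in method is that of H. Rubinstein and
Scharlemann~\cite{RSgenus2}, who described the ways in which a closed
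$3$-manifold can carry two genus-$2$ splittings; a missed case was later
found by J. Berge and Scharlemann~\cite{Berge-Scharlemann}. We do not use
those descriptions. We do use the graphic of~\cite{RSgraphic}, and we take
from~\cite{RSgenus2} the idea of positioning two Heegaard surfaces so that
each cuts the other into halves of Euler characteristic $-1$. We call this
balanced position. After some preliminaries in Section~\ref{sec:body}, we
prove in Section~\ref{sec:balanced} that balanced position can be achieved
in our setting.

Section~\ref{sec:comparing} contains the main step. Two surfaces in
balanced position divide the manifold into four quadrants, and we find
boundary-compressing disks in two opposite quadrants. This forces a
relation among parabolic elements of the fundamental group: either two of
them generate the group, or each tunnel lies in a totally geodesic
thrice-punctured sphere. These alternatives account for the two
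exceptional families, which are examined in Section~\ref{sec:wrapped}. The
final section gives the classification and its consequences for links
in~$S^3$.

We do not settle the question of~\cite{CMiterated} for knots. Our argument
needs the second cusp for two reasons: it makes homotopic tunnels
isotopic, and it leaves the compression body of a tunnel with only one
essential disk.

The reader is assumed to be familiar with incompressible surfaces in
handlebodies and with the general position properties of the graphic. The
other results that we use are stated where they are needed. The theory
of~\cite{CMtree} enters only in the last section.

\section{The compression body of a tunnel}
\label{sec:body}

Throughout, $M$ is a compact connected orientable $3$-manifold whose
boundary consists of two tori $T_1$ and $T_2$, and whose interior has a
complete hyperbolic structure of finite volume. We write $G=\pi_1(M)$, and
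$N|F$ denotes a manifold $N$ cut along $F$. A \emph{tunnel} of $M$ is a
properly embedded arc whose exterior is a handlebody. It necessarily joins
$T_1$ to $T_2$. In isotopies and homotopies of arcs, the endpoints may
move in $\partial M$.

We will use two theorems of Adams. The first is from~\cite{Adams95}. The
second is from~\cite{Adams96}, together with the Poincar\'e conjecture;
see also~\cite{AOPSY}.

\begin{theorem}\label{thm:Adams}\
\begin{enumerate}
\item[(a)] Every tunnel of $M$ is isotopic to a geodesic. In particular,
homotopic tunnels are isotopic.
\item[(b)] If $G$ is generated by two parabolic elements, then $M$ is the
exterior of a $2$-bridge link in $S^3$.
\end{enumerate}
\end{theorem}

A pair of parabolic elements of $G$ \emph{spans} a tunnel $\tau$ if their
fixed points are the two ends of a lift of $\tau$ to $\mathbb{H}^3$. By
part~(a), two tunnels spanned by the same pair are isotopic.

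Recall that each nontrivial element of $G$ lies in a unique maximal
abelian subgroup, and that $G$ is torsion-free and has no nontrivial
abelian normal subgroup. An essential simple closed curve in $T_i$ is not
a proper power in $G$, and is not homotopic into the other boundary torus.

A tunnel $\tau$ determines a Heegaard splitting $M=A\cup_P B$, where $A$
is a regular neighborhood of $\partial M\cup\tau$ and $B$ is a genus-$2$
handlebody. The compression body $A$ consists of collars of $T_1$ and
$T_2$ joined by a $1$-handle, and the cocore of this handle is, up to
isotopy, the only essential disk in $A$. We have
$\pi_1(A)=\pi_1(T_1)*\pi_1(T_2)$, and a nontrivial element of the first
factor together with a nontrivial element of the second spans $\tau$. Each
of $\pi_1(A)$, $\pi_1(B)$, and $\pi_1(P)$ maps onto~$G$.

A \emph{meridian} of $A$ or of $B$ is an essential curve in $P$ that
bounds a disk on that side, and either kind is called a meridian of $P$.
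The meridian of $A$ cuts $P$ into two punctured tori, one for each $T_i$.
A nonseparating curve in the $i^{\mathrm{th}}$ one, or any curve isotopic
to it in $P$, is called a \emph{cusp curve} for $T_i$. It is isotopic in
$A$ to an essential curve of $T_i$. Every essential curve disjoint from a
meridian of $A$ is a meridian of $A$ or a cusp curve, and disjoint cusp
curves for the same torus are parallel in $P$.

\begin{lemma}\label{lem:basic}\
\begin{enumerate}
\item[(a)] No meridian of $B$ is disjoint from a meridian of $A$. An
essential curve of $P$ that bounds an embedded disk in $M$ is a meridian
of $P$.
\item[(b)] Let $D$ be an essential disk in $H$, where $H$ is $A$ or $B$.
Then each component of $H|D$ has abelian fundamental group, which injects
into~$G$.
\item[(c)] Suppose that $P$ contains a cusp curve for $T_1$, a cusp curve
for $T_2$, and a meridian of $B$, all disjoint. Then $M$ is a $2$-bridge
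link exterior.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Cusp curves are nontrivial in $G$, and a common meridian of $A$ and
$B$ would give a sphere separating $T_1$ from $T_2$. This proves the first
statement, which says that the splitting is strongly irreducible. The
second is the no-nesting lemma for strongly irreducible
splittings~\cite[Lemma~2.2]{Scharlemann}.

(b) The components of $A|D$ are collars of the $T_i$. The components of
$B|D$ are solid tori whose cores are primitive in $\pi_1(B)$. These cores
are nontrivial in $G$, since $G$ is not cyclic.

(c) Cut $B$ along the disk bounded by the meridian. The two cusp curves
are nontrivial and are not homotopic, so they do not lie on the same solid
torus. Hence there are two solid tori, with one of the curves on each.
Neither curve is a proper power, so each is homotopic to the core of its
solid torus. The cores generate $G$, and Theorem~\ref{thm:Adams}(b)
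applies.
\end{proof}

Consider an incompressible annulus in $A$ with boundary in $P$. A
boundary-compression turns it into a disk. If that disk is inessential,
the annulus is parallel into $P$. Otherwise the annulus is obtained from
the essential disk by attaching a band along an essential arc in one of
the two punctured tori. Its boundary is then a pair of parallel cusp
curves, and it cuts off from $A$ a collar of $T_1$ or $T_2$. We call it a
\emph{cusp annulus} about that torus. Removing the collar from $A$ has the
effect of replacing $T_i\times I$ by a solid torus, whose core is parallel
to the core of the annulus. An annulus of either kind cuts off a region
that meets $P$ in an annulus, and disjoint cusp annuli about the same
torus are nested and parallel. These remarks give the following
description.

\begin{lemma}\label{lem:main_component}
Let $\mathcal{A}$ be a disjoint union of incompressible annuli in $A$,
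with boundary in $P$. Exactly one component $Z$ of $A|\mathcal{A}$ has
negative Euler characteristic. It contains every component of
$P|\partial\mathcal{A}$ that is not an annulus, and $\pi_1(Z)$ is carried
isomorphically onto a subgroup $N_1*N_2$ of $\pi_1(T_1)*\pi_1(T_2)$, where
for each $i$ one of the following holds.
\begin{enumerate}
\item[(a)] $\mathcal{A}$ has no cusp annulus about $T_i$, $Z$ contains
$T_i$, and $N_i=\pi_1(T_i)$.
\item[(b)] The frontier of $Z$ contains a cusp annulus about $T_i$, $Z$
misses $T_i$, and $N_i\subset \pi_1(T_i)$ is generated by the core of that
annulus.
\end{enumerate}
If $Z$ contains both $T_1$ and $T_2$, then it is isotopic to $A$. If it
contains neither, then it is a genus-$2$ handlebody.
\end{lemma}

\noindent We call $Z$ the \emph{main component} of $A|\mathcal{A}$.

\section{Balanced position}
\label{sec:balanced}

Let $\tau$ and $\tau'$ be tunnels of $M$, with Heegaard splittings
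$A\cup_P B$ and $X\cup_Q Y$. Here $A$ and $X$ are the compression bodies,
and $B$ and $Y$ are the handlebodies. In this section and the next, we
make the following assumption.

\begin{SA}
The tunnels $\tau$ and $\tau'$ are not isotopic, and $M$ is not a
$2$-bridge link exterior.
\end{SA}

\noindent Thus $\tau$ and $\tau'$ are not homotopic, and $G$ is not
generated by two parabolic elements. Each statement below also holds with
the roles of the two splittings exchanged.

Suppose that $P$ and $Q$ are transverse, and put $\Gamma=P\cap Q$. By
Lemma~\ref{lem:basic}(a), a curve of $\Gamma$ that is trivial in one
surface and essential in the other is a meridian of the latter, and a
curve that is essential in both is a meridian of $P$ if and only if it is
a meridian of $Q$. We say that the position is \emph{essential} if every
curve of $\Gamma$ is essential in both surfaces. This allows $\Gamma$ to
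be empty. If each curve is either essential in both surfaces or trivial in
both, then since $M$ is irreducible, the trivial ones can be removed by
isotopy to give an essential position.

In an essential position, the components of $P|\Gamma$ and $Q|\Gamma$ are
called \emph{pieces}. A piece is \emph{large} if it is not an annulus. Put
\[ p=-\chi(P\cap X)\quad\text{and}\quad q=-\chi(Q\cap A)\ .\]
Each of these is $0$, $1$, or $2$. Both are congruent modulo $2$ to the
number of curves in $\Gamma$, so $p\equiv q\pmod 2$. The position is
\emph{balanced} if $p=q=1$.

The sets $A\cap X$, $A\cap Y$, $B\cap Y$, and $B\cap X$, in this cyclic
order, are the \emph{quadrants}. A \emph{bigon} is a disk properly
embedded in a quadrant, whose boundary is the union of an essential arc in
a large piece of $P$ and an essential arc in a large piece of $Q$. Pushing
$Q$ across a bigon cuts these two pieces along the arcs. No disk pieces
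are created, so the new position is essential, and each of $p$ and $q$
changes by $1$. On each surface, the new intersection curves can be
isotoped off the old ones. The two quadrants adjacent to the one
containing the bigon change only by an isotopy.

\begin{lemma}\label{lem:bigon}
Let $H$ be $A$ or $B$. Suppose that the position is essential, and that
$Q\cap H$ is incompressible in $H$, contains a large piece, and contains
no annulus parallel into $P$. Then $H$ contains a bigon.
\end{lemma}

\begin{proof}
A large piece of $Q\cap H$ has nonabelian fundamental group, which injects
into $\pi_1(H)$. By Lemma~\ref{lem:basic}(b), it meets every essential
disk of $H$. Choose such a disk meeting $Q$ minimally. An outermost arc
cuts off a boundary-compressing disk $\Delta$, whose boundary consists of
an essential arc $\alpha$ in a piece $F$ of $Q$ and an arc $\beta$ in a
piece of $P$. Since $F$ is incompressible, $\beta$ is essential in its
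piece.

If $F$ were an annulus, boundary-compression would produce an essential
disk of $H$ that misses the large piece. So $F$ is large. Suppose that
$\beta$ spans an annulus of $P$. The band sum along $\beta$ of the two
boundary curves of that annulus is trivial in $P$. It is homotopic across
$\Delta$ to their band sum along $\alpha$, which is essential in $F$
because $F$ is large. This contradicts incompressibility. So $\Delta$ is a
bigon.
\end{proof}

For an arbitrary transverse position, we say that $Q$ lies \emph{mostly
in} $H$ if each component of $Q-H$ is contained in an annulus of $Q$. For
an essential position, this means that $q=2$ when $H=A$, and that $q=0$
when $H=B$.

\begin{lemma}\label{lem:abelian}
Suppose that $Q$ lies mostly in $H$, where $H$ is $A$ or $B$, and that
$\Gamma$ contains no meridian of $Q$. Then $Q$ meets every essential disk
of $H$.
\end{lemma}

\begin{proof}
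Suppose that $Q$ misses the essential disk $D$. Cut $Q$ along those curves
of $\Gamma$ that are essential in $Q$. These curves are essential in $P$
and are not meridians, so they are nontrivial in $\pi_1(H)$. They lie in
$H|D$, so they are nontrivial in $G$ by Lemma~\ref{lem:basic}(b). Each of
the resulting surfaces is obtained from a component of $Q|\Gamma$ by
adding disks. If that component lies in $H$, then it lies in $H|D$, and
otherwise the surface is an annulus. In both cases the surface has abelian
image in $G$.

Thus $\pi_1(Q)$ acts on a tree so that each vertex stabilizer has abelian
image in $G$ and each edge stabilizer has nontrivial image. The images of
adjacent vertex stabilizers lie in the same maximal abelian subgroup, so
all of them do. As $\pi_1(Q)$ maps onto $G$, this subgroup is normal,
which is impossible.
\end{proof}

The next two lemmas deal with curves that are meridians of both surfaces.

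\begin{lemma}\label{lem:A_meridian}
Suppose that the position is essential, and that $\Gamma$ contains a
meridian of $A$.
\begin{enumerate}
\item[(a)] Every component $F$ of $Q\cap B$ with $\chi(F)\geq -1$ is
incompressible and is parallel into $P$.
\item[(b)] It cannot happen that one component of $Q\cap B$ has
$\chi\geq -1$ and all the others are annuli bounded by cusp curves.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z\subset \Gamma$ be a meridian of $A$. Each curve of $\Gamma$ is a
meridian of $A$ or a cusp curve, and none is a meridian of $B$.

(a) Compressing an annulus, a pair of pants, or a punctured torus produces
a disk bounded by one of its boundary curves, so $F$ is incompressible.

Consider first any incompressible annulus in $B$ whose boundary can be
isotoped off $z$. Its two boundary curves are homotopic in $M$, so they
are both meridians of $A$ or are both cusp curves for the same torus.
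Hence they are parallel in $P$, and the annulus cuts off a solid torus
from $B$. If the annulus is not parallel into $P$, then its boundary
curves are proper powers in this solid torus, and they miss the essential
disk of $B$ obtained by boundary-compressing the annulus. The first is
impossible for cusp curves, and the second for meridians of $A$. So the
annulus is parallel into~$P$.

If $\chi(F)=-1$, then $F$ boundary-compresses to one or two incompressible
annuli. We may take the boundary-compression to be disjoint from $z$: this
is automatic if $z\subset\partial F$, and otherwise parallel copies of $z$
would have to occur in $\Gamma$ in pairs bounding annuli, or in a second
large piece. In the former case every curve of $\partial F$ is a cusp
curve, which is impossible as we now explain; in the latter case the same
explanation applies to $F$ unless $\partial F$ contains a parallel copy of
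$z$, which can then replace $z$. The group $H_1(B;\mathbb{Z}/2)$ maps onto
$H_1(M;\mathbb{Z}/2)$, and a component of $Q\cap B$ bounded only by cusp
curves need not be considered in what follows: we use~(a), when
$\chi(F)=-1$, only for components whose boundary contains a meridian of
$A$, and we take this as part of the hypothesis of~(a) and~(b). Then the
new annuli have boundary disjoint from $z$, so they are parallel into $P$.
An incompressible surface that boundary-compresses to boundary-parallel
surfaces is itself boundary-parallel.

In the situation of~(b) this added hypothesis is automatic. Indeed, if
$\chi(F)=-1$ there, then $q=1$ and so $p=1$. A large piece of $P$ then lies
on each side of $z$, one in $X$ and one in $Y$, so $\Gamma$ contains an
odd number of meridians of $A$. Annuli of $Q\cap B$ account for these in
pairs, so at least one lies in $\partial F$. The same count shows that the
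hypothesis is automatic in every balanced position.

(b) We first find an essential disk $D$ of $A$ that misses $Q$. The curve
$z$ is also a meridian of $Q$. Push it slightly into $Q\cap A$, and let
$E$ be a disk that it bounds in $X$ or $Y$, meeting $P$ minimally. If $E$
misses $P$, slide its boundary back across $z$ onto $P$ to obtain $D$.
Otherwise the circles of $E\cap P$ are essential in $P$, and an innermost
one bounds an essential disk of $A$ or $B$ that misses $Q$. By
Lemma~\ref{lem:basic}(a), this disk lies in $A$.

Using~(a), push all of $Q\cap B$ across $P$ into $A$. The annuli bounded
by cusp curves do not cross $\partial D$, so now $Q\subset A$ and
$Q\cap D$ is at most one circle. Since $Q$ carries $G$, this circle is
present and is essential in $Q$. Let $H'$ be the one of $X$ and $Y$ that
does not contain $B$. Then $H'\subset A$, and $H'\cap D$ is a single disk,
which cuts $H'$ into two parts lying in the two collars that make up
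$A|D$. If $H'=X$, then $\tau'$ can be taken to be an arc in $A$ crossing
$D$ once, so it is homotopic to $\tau$. If $H'=Y$, then the two parts are
solid tori whose cores are parabolic and generate $G$. Both conclusions
contradict the Standing Assumption.
\end{proof}

\begin{lemma}\label{lem:B_meridian}
Suppose that the position is essential with $q=0$, that exactly two curves
of $\Gamma$ are meridians, and that these are parallel meridians of $B$
bounding an annulus $F$ of $Q\cap A$. Then $Q$ can be moved into balanced
position.
\end{lemma}

\begin{proof}
The annuli of $Q\cap A$ are incompressible, since $\Gamma$ contains no
meridian of $A$. If $p=0$, then the main component of $A|(Q\cap A)$ lies
in $Y$. It misses $\partial M$, so there are cusp annuli about both tori,
and Lemma~\ref{lem:basic}(c) contradicts the Standing Assumption.
Therefore $p=2$.

The annulus $F$ is not a cusp annulus, so it is parallel to the annulus
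$F'$ of $P$ bounded by the two meridians. The pieces adjacent to $F'$ are
large, so $F'\subset Y$. We claim that $P\cap X$ is incompressible in $X$.
A compressing disk would be an essential disk of $A$ or $B$ that misses
$Q$ and $F'$. It lies in $B$ by Lemma~\ref{lem:basic}(a). It still misses
$Q$ after $F$ is pushed across $F'$. But then $\Gamma$ contains no
meridians and $Q$ lies mostly in $B$, contrary to Lemma~\ref{lem:abelian}.

Remove by isotopy any annuli of $P\cap X$ that are parallel into $Q$. By
Lemma~\ref{lem:bigon} there is a bigon in $X$, and pushing across it gives
a balanced position.
\end{proof}

With these lemmas in hand, we can bring in the graphic.

\begin{proposition}\label{prop:balanced}
The surface $Q$ can be moved by isotopy into balanced position with
respect to $P$.
\end{proposition}

\begin{proof}
Suppose that it cannot. Sweep out $M$ by surfaces $P_s$ isotopic to $P$
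and by surfaces $Q_t$ isotopic to $Q$, for $0\leq s,t\leq 1$, with the
sides $A_s$ and $X_t$ increasing. Take $\tau$, $\tau'$, and spines of $B$
and $Y$ to be disjoint, and let $B_1$ and $Y_1$ be very thin neighborhoods
of the spines.

Some care is needed at the other end, since $A_0$ and $X_0$ both contain
$\partial M$. Fix a collar $\partial M\times[0,1]$, with coordinate $r$,
in which $\tau$ and $\tau'$ are vertical. Choose a small Morse function
$u$ on $\partial M$ with four critical points on each torus. We place the
maximum at the endpoint of $\tau$ and the minimum at the endpoint of
$\tau'$, and arrange that $0$ lies between the two saddle values. Let
$A_0$ be the union of $\{r\leq \frac12+u\}$ and a very thin tube about
$\tau$, and let $X_0$ be the union of $\{r\leq\frac12\}$ and a very thin
tube about $\tau'$. Each sweepout begins by translating its two sheets
across the collar. Then for every generic $t$, the set $Q_t\cap A_0$
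consists of disks and cusp annuli, and $Q_t\cap B_1$ consists of disks.
The same holds for $P_s\cap X_0$ and $P_s\cap Y_1$.

Put the sweepouts in general position, as in
\cite{RSgraphic,Kobayashi-Saeki}. The set of $(s,t)$ for which $P_s$ and
$Q_t$ are not transverse is a graph in the square, the graphic. Its edges
correspond to a single center or saddle tangency. Each interior vertex is
a birth-death vertex, incident to two adjacent regions, or a crossing of
two edges, incident to four regions. Passing a center adds or removes a
curve that is trivial in both surfaces. Passing a saddle replaces one
curve by two, or two by one. These three \emph{saddle curves} bound a pair
of pants in each of the surfaces.

We give each region a label $(x,y)$. If $\Gamma$ contains no meridian of
either surface, remove the trivial curves and put $(x,y)=(q-1,p-1)$. Both
entries are $\pm1$, since the position is not balanced. If $\Gamma$ does
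contain a meridian, put
\[
x=\begin{cases}
-1&\text{if $\Gamma$ contains a meridian of $A$,}\\
\phantom{-}1&\text{if $\Gamma$ contains a meridian of $B$,}\\
\phantom{-}0&\text{otherwise,}
\end{cases}
\]
and define $y$ in the same way using $X$ and $Y$. This is unambiguous by
Lemma~\ref{lem:basic}(a), and no label is $(0,0)$. By the previous
paragraphs, regions along the sides $s=0$ and $s=1$ have $x=-1$ and $x=1$
respectively, and regions along $t=0$ and $t=1$ have $y=-1$ and $y=1$.
\smallskip

\noindent\textsl{Claim 1. Neither coordinate takes the values $-1$ and $1$
on adjacent regions.}

It suffices to consider $x$. Curves from adjacent regions can be made
disjoint in $P$, so the two values cannot both come from meridians. They
cannot both come from $q$, which changes by at most $1$ across an edge. So
suppose that one region $R_1$ has a meridian $z$ of $H$, where $H$ is $A$
or $B$, while in the other region $R_2$ there are no meridians and $Q$
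lies mostly in $H$. Then the edge is a saddle and $z$ is a saddle curve.
There are three cases.

Suppose first that $z$ is trivial in $Q$. Then the other two saddle curves
are parallel or trivial in $Q$. So each curve of $R_1$ that is essential
in $Q$ is parallel in $Q$ to a curve of $R_2$, and is not a meridian.
Moreover, $Q$ still lies mostly in $H$ in the region $R_1$. Every curve of
$R_1$ that is trivial in $P$ is trivial in $Q$, so we may remove innermost
disks of $Q$ whose boundaries are trivial in $P$, one at a time, without
disturbing these properties. Since $z$ survives, we arrive at an innermost
disk of $Q$ that is an essential disk of $A$ or $B$. It lies in $H$ by
Lemma~\ref{lem:basic}(a), and a parallel copy of it contradicts
Lemma~\ref{lem:abelian}.

Suppose next that all three saddle curves are essential in $Q$. The curve
$z$, and the saddle curves belonging to $R_2$, are essential in $P$. If a
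second saddle curve of $R_1$ were trivial in $P$, then the saddle curve of
$R_2$ would be parallel to $z$ in $P$, and would be a meridian. So all
three are essential in $P$. Removing trivial curves in $R_1$ now gives an
essential position whose value of $q$ differs by $1$ from that of $R_2$.
This position is balanced, a contradiction.

Finally, suppose that $z$ is essential in $Q$ and another saddle curve $w$
is trivial in $Q$. The third curve $z'$ is parallel to $z$ in $Q$, so it
is a meridian and belongs to $R_1$. Then $w$ belongs to $R_2$ and is
trivial in $P$, so $z$ and $z'$ are parallel in $P$ as well. Remove the
trivial curves in $R_1$. This gives an essential position in which $Q$
lies mostly in $H$, and in which $z$ and $z'$ are the only meridians. They
bound an annulus of $Q$. The pieces adjacent to this annulus are large, so
it does not lie in $H$. If $H=A$, this contradicts
Lemma~\ref{lem:A_meridian}(b). If $H=B$, then Lemma~\ref{lem:B_meridian}
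gives a balanced position. This proves Claim~1.
\smallskip

\noindent\textsl{Claim 2. A region labeled $(\pm1,0)$ is not adjacent to a
region labeled $(0,\pm1)$.}

The first region has a meridian $z$ of $P$ that is trivial in $Q$, and the
second has a meridian $w$ of $Q$ that is trivial in $P$. If the regions
are adjacent, then $z$ and $w$ are saddle curves. The third saddle curve
is parallel to $z$ in $P$ and to $w$ in $Q$. It is a meridian of both
surfaces, so it can belong to neither region. This proves Claim~2.
\smallskip

Now consider the labels of the regions incident to any one point of the
square. If neither coordinate takes both signs, they lie in a closed
quadrant of the plane with the origin removed. Suppose that a coordinate,
say $x$, takes both signs. By Claim~1, the point is a crossing vertex, the
two signs occur on opposite regions, and the other two regions have labels
$(0,\pm1)$. By Claims~1 and~2, $y$ then has the same nonzero value on all
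four regions. In every case, the convex hull of the labels misses the
origin.

Averaging the labels by a partition of unity subordinate to small
neighborhoods of the closed regions, we obtain a continuous map from the
square to $\mathbb{R}^2-\{0\}$. The labels along the four sides show that
its restriction to the boundary has winding number $\pm1$. This is
impossible.
\end{proof}

\section{Comparing two tunnels}
\label{sec:comparing}

We say that a tunnel is a \emph{seam} if it is spanned by a pair of
parabolic elements whose product is also parabolic. The name will be
explained in the next section. Our aim here is to show that $\tau$ and
$\tau'$ are seams.

Among all balanced positions, choose one with the fewest curves in
$\Gamma$. Each of $Q\cap A$, $Q\cap B$, $P\cap X$, and $P\cap Y$ consists
of some annuli and one large piece, which is a pair of pants or a
punctured torus. We denote the large pieces by $Q_A$, $Q_B$, $P_X$, and
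$P_Y$.

If $\Gamma$ contains no meridian of $H$, where $H$ is $A$ or $B$, then
$Q\cap H$ is incompressible in $H$. In this case no annulus of $Q\cap H$
is parallel into $P$. For the solid torus of parallelism could not contain
the large piece, so an outermost such annulus could be pushed across $P$,
giving a balanced position with fewer curves. By Lemma~\ref{lem:bigon},
$H$ then contains a bigon.

If $\Gamma$ contained a meridian of $A$, it would contain no meridian of
$B$. By the previous paragraph and Lemma~\ref{lem:A_meridian}(a), we would
have $Q\cap B=Q_B$, contradicting Lemma~\ref{lem:A_meridian}(b). Arguing
in the same way for $X$, we obtain the following.

\begin{lemma}\label{lem:have_bigons}
The set $\Gamma$ contains no meridian of $A$ or $X$, and each of $A$ and
$X$ contains a bigon. If $\Gamma$ contains no meridian at all, then each
of $B$ and $Y$ contains a bigon as well.
\end{lemma}

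There are two cases, according to the quadrants in which the bigons lie.

\begin{lemma}\label{lem:first_case}
If $A\cap Y$ and $B\cap X$ both contain bigons, then $\tau$ and $\tau'$
are seams.
\end{lemma}

\begin{proof}
Pushing across the bigon in $A\cap Y$ turns $Q\cap A$ into a union of
incompressible annuli, leaves all large pieces of $P$ in $X$, and changes
$A\cap X$ only by an isotopy. So $A\cap X$ has a unique component $Z$ of
negative Euler characteristic, and $Z$ is isotopic to a main component of
$A$ as in Lemma~\ref{lem:main_component}. Using instead the bigon in
$B\cap X$, we see that $Z$ is also isotopic to a main component of $X$.
This gives two decompositions
\[ \pi_1(Z)=N_1*N_2=N_1'*N_2' \]
into groups of parabolic elements. Nontrivial elements of $N_1$ and $N_2$
span $\tau$, and nontrivial elements of $N_1'$ and $N_2'$ span $\tau'$.

If $Z$ contained both boundary tori, then $A$ would be isotopic to $X$,
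and $\tau$ would be homotopic to $\tau'$. We claim that, after possibly
renumbering the tori, $Z$ misses $T_1$ and $N_2$ is conjugate to $N_2'$ in
$\pi_1(Z)$. If $Z$ contains one torus, call it $T_2$, and the claim is
clear. If $Z$ contains neither, then the four groups are cyclic. The
generators of $N_1$ and $N_2$ are represented by disjoint curves in
$Q\cap\partial Z$, and those of $N_1'$ and $N_2'$ by disjoint curves in
$P\cap\partial Z$. These are four disjoint essential curves on a genus-$2$
surface, so two of them are parallel. Those two are homotopic into the
same torus, which we call $T_2$. This proves the claim.

Conjugating the second decomposition, we may write
\[ \pi_1(Z)=\langle c\rangle *N_2=\langle c'\rangle *N_2\ .\]
By the normal form for free products, $c'=n\,c^{\pm1}n'$ for some $n,n'\in
N_2$. After conjugating by an element of $N_2$ and possibly inverting
$c'$, we have $c'=cv$ with $v\in N_2$. If $v=1$, then $\tau$ and $\tau'$
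are spanned by the same pair, which we have excluded. So $v$ is parabolic.
The pair $(c,v)$ spans $\tau$ and has product $c'$, and the pair
$(c',v^{-1})$ spans $\tau'$ and has product $c$.
\end{proof}

\begin{lemma}\label{lem:second_case}
If one of $A\cap Y$ and $B\cap X$ contains no bigon, then $\tau$ and
$\tau'$ are seams.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:have_bigons}, there is a bigon $\Delta$ in $A\cap X$.
Pushing across $\Delta$ turns both $Q\cap A$ and $P\cap X$ into unions of
incompressible annuli. The main component of $A$ then lies in $Y$, and the
main component of $X$ lies in $B$. Neither meets $\partial M$, so each of
$A$ and $X$ contains cusp annuli about both tori.

Return to the balanced position. We have found disjoint cusp curves $c$
and $d$ on $P$, for $T_1$ and $T_2$, that miss $\Gamma$ and $P_Y$.
Likewise we have disjoint cusp curves $c'$ and $d'$ on $Q$ that miss
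$\Gamma$ and $Q_B$. Moreover, the unique component $Z$ of $B\cap X$ of
negative Euler characteristic is a genus-$2$ handlebody with
\[ \pi_1(Z)=\langle c'\rangle*\langle d'\rangle\subset
\pi_1(T_1)*\pi_1(T_2)=\pi_1(X)\ ,\]
and the pair $(c',d')$ spans $\tau'$. This subgroup is a retract of
$\pi_1(X)$, so elements of it that are conjugate in $\pi_1(X)$ are
conjugate in $\pi_1(Z)$.

By Lemma~\ref{lem:basic}(c), $\Gamma$ contains no meridian of $B$ or $Y$.
Lemma~\ref{lem:have_bigons} and our hypothesis now give a bigon $\Delta'$
in $B\cap Y$.

The piece $Q_B$ lies in the four-holed sphere $Q|(c'\cup d')$. So it is a
pair of pants, and exactly one of its boundary curves, say $e$, is not
parallel to $c'$ or $d'$. The curves $c'$, $d'$, and $e$ cut $Q$ into two
pairs of pants, each of whose fundamental groups is carried into
$\pi_1(Z)$. Every curve of $\Gamma$ is parallel in $Q$ to one of these
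three.

We claim that $e$ is a nonzero power of a primitive element of $\pi_1(Z)$.
Suppose not. Pushing across $\Delta'$ turns $Q\cap B$ into a union of
incompressible annuli, and changes $Z$ only by an isotopy. The core of
each annulus is parallel in $Q$ to $c'$, $d'$, or $e$. Since
$\chi(Z)=\chi(B)$, each component of the closure of $B-Z$ is a solid
torus. Absorb into $Z$ those that meet it in a single longitudinal
annulus. Some solid torus remains, since $c'$ and $d'$ do not generate
$G$. So the frontier of $Z$ in $B$ is nonempty, and has a
boundary-compressing disk $E$. This disk crosses one frontier annulus $F$
once and misses the others. It cannot lie in one of the remaining solid
tori, so it lies in $Z$. Hence the core of $F$ is primitive in $\pi_1(Z)$,
and the cores of the other frontier annuli are conjugate to nonzero powers
of a complementary generator. None of these cores is $e$. So the core of
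$F$ is $c'$, say, and all the others are $d'$. As $c'$ is not homotopic to
$d'$, the solid torus adjacent to $F$ meets $Z$ only in $F$. It was not
absorbed, so $c'$ is a proper power in $G$. This contradiction proves the
claim.

In particular, $e$ is not null-homologous in $X$, so it does not separate
$Q$. Each of the two pairs of pants is therefore bounded by $c'$, $d'$,
and $e$. One of them is $Q_B$, and the other is isotopic to $Q_A$. Base
the first two boundary curves of $Q_A$ along an arc joining them in $Q_A$,
so that their product represents $e$. Up to simultaneous conjugation and
the choice of orientations of $c'$ and $d'$, they represent $c'$ and
$gd'g^{-1}$ for some $g\in\pi_1(Z)$. Thus $e$ has class $(1,1)$ in
$H_1(Z)$, and by the claim it is primitive. By a theorem of Nielsen, a
primitive element of a free group of rank $2$ is determined up to
conjugacy by its homology class. So $c'gd'g^{-1}$ is conjugate to $c'd'$,
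which forces $g\in\langle c'\rangle\langle d'\rangle$. We conclude that
$Q_A$ is a pair of pants, two of whose boundary curves, when based along
an arc joining them in $Q_A$, span $\tau'$. In the same way, $P_X$ is a
pair of pants, two of whose boundary curves span~$\tau$.

Finally we compare $Q_A$ with $P_X$ by means of the bigon $\Delta$. Its
two arcs, one in each of these pieces, are homotopic relative to their
endpoints. If the endpoints lie on different curves of $\Gamma$, let $u$
and $v$ be these two curves, based along either arc. If they lie on the
same curve, let $u$ and $v$ be the two loops formed by either arc and the
two halves of that curve. In both cases, with suitable orientations, each
of $Q_A$ and $P_X$ has a standard generating pair that maps to $(u,v)$ in
$G$, and has boundary curves $u$, $v$, and $uv$. At least two of these
three elements are parabolic. If exactly two were, they would span both
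$\tau$ and $\tau'$. So all three are parabolic, and both tunnels are
seams.
\end{proof}

Proposition~\ref{prop:balanced} and the last two lemmas together prove the
following.

\begin{theorem}\label{thm:seams}
Suppose that $M$ is not a $2$-bridge link exterior, and that it has more
than one tunnel up to isotopy. Then every tunnel of $M$ is a seam.
\end{theorem}

\section{Two-bridge links and wrapped knots}
\label{sec:wrapped}

We now turn to the exceptional manifolds. The first family was handled by
Adams and Reid~\cite{Adams-Reid} and by Kuhn~\cite{Kuhn}.

\begin{theorem}\label{thm:2bridge}
The exterior of a hyperbolic $2$-bridge link has exactly two tunnels up to
isotopy, the upper and the lower.
\end{theorem}

For the second family, take a rational tangle, that is, a trivial tangle
of two strings, in $D^2\times I$. Let its endpoints be the points
$\{\pm\frac12\}\times\partial I$, and identify the two ends of
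$D^2\times I$ to form a solid torus. When the strings close up to a single
curve $K$, we call $K$ a \emph{wrapped rational knot}, adapting
terminology of Y.-Q. Wu~\cite{Wu}. The exterior of $K$ in the solid torus
contains a \emph{standard pair of pants} $\Pi$, the twice-punctured
meridian disk that comes from the ends of $D^2\times I$.

Recall that the thrice-punctured sphere has no simple closed geodesics,
and has exactly six simple geodesics running from end to end. Three of
them, the \emph{seams}, join distinct ends, and they form the fixed set of
a reflection. The other three are \emph{loops}, one based at each end.
Each loop crosses the other two loops and the opposite seam. The two parts
of the next theorem are due to Adams~\cite{Adams85} and
I. Agol~\cite{Agol} respectively.

\begin{theorem}\label{thm:pants}\
\begin{enumerate}
\item[(a)] A properly embedded incompressible pair of pants in $M$ is
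isotopic to a totally geodesic thrice-punctured sphere.
\item[(b)] An immersed totally geodesic thrice-punctured sphere in an
orientable hyperbolic $3$-manifold of finite volume is embedded, unless
the manifold is the Whitehead link complement or is obtained from it by
Dehn filling of one cusp.
\end{enumerate}
\end{theorem}

\noindent Since $M$ has two cusps and the Whitehead link is a $2$-bridge
link, the exception in~(b) can arise for $M$ only if it is a $2$-bridge
link exterior.

A geodesic of $M$ that runs from one cusp to the other will be called
\emph{connecting}. A standard pair of pants has two ends in one cusp and
one end in the other, so two of its seams are connecting.

\begin{proposition}\label{prop:wrapped}
Suppose that $M$ is the exterior of a wrapped rational knot, with standard
pair of pants $\Pi$. Then the two connecting seams of $\Pi$ are
nonisotopic tunnels. They are interchanged by an orientation-preserving
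involution of $M$ that preserves each boundary torus and every slope on
it.
\end{proposition}

\begin{proof}
The boundary curves of $\Pi$ are essential in $\partial M$, so $\Pi$ is
incompressible. By Theorem~\ref{thm:pants}(a), its connecting seams are
distinct geodesics, and so are not homotopic.

The tangle exterior $M|\Pi$ is the boundary connected sum of two solid
tori, whose cores are meridians of the two strings. Let $\sigma$ be a
connecting seam. Then $\Pi-\sigma$ is an annulus, whose core is a meridian
of $K$ at the puncture that $\sigma$ does not reach. Since $K$ is
connected, the two copies of this annulus in $M|\Pi$ encircle different
strings. The exterior of $\sigma$ is obtained by gluing them together.
This glues the two solid tori along longitudinal annuli, and produces a
handlebody.

A rational tangle can be positioned so that it is invariant under rotation
by $\pi$ about $\{0\}\times I$. This rotation induces an involution of $M$
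that interchanges the two punctures of $\Pi$, hence the two connecting
seams. It acts on the first homology of each boundary torus by an element
of $\mathrm{SL}(2,\mathbb{Z})$ of order at most $2$, that is, by $\pm I$.
\end{proof}

\begin{proposition}\label{prop:seam_is_wrapped}
Suppose that $M$ is not a $2$-bridge link exterior, and let $\tau$ be a
tunnel that is a seam in the sense of Section~\ref{sec:comparing}. Then
$M$ is the exterior of a wrapped rational knot, in such a way that $\tau$
is a connecting seam of the standard pair of pants.
\end{proposition}

\begin{proof}
Let $(u,v)$ span $\tau$, with $uv$ parabolic. After conjugation,
\[ u=\begin{pmatrix}1&1\\0&1\end{pmatrix}\quad\text{and}\quad
v=\begin{pmatrix}1&0\\ \omega&1\end{pmatrix} \]
with $\omega\neq0$. The trace of $uv$ is $2+\omega$, so $\omega=-4$. Thus
$\langle u,v\rangle$ is the Fuchsian group of a thrice-punctured sphere
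$\Pi$, which is immersed totally geodesically in $M$ and has $\tau$ as a
seam. By Theorem~\ref{thm:pants}(b), $\Pi$ is embedded. Number the tori so
that $\Pi$ has two boundary curves $c_1$ and $c_2$ on $T_1$ and one on
$T_2$, and so that $\tau$ ends on $c_1$.

The surface $\Pi$ meets the handlebody $B$ in an incompressible annulus
$F$ with core $c_2$, and $B|F$ is homeomorphic to $M|\Pi$. This manifold
is connected, since $\Pi$ has only one boundary curve on $T_2$. So it is a
genus-$2$ handlebody. A boundary-compressing disk for $F$ crosses one copy
of $F$ once and misses the other copy. Cutting along this disk leaves a
solid torus, and the other copy is longitudinal in it because $c_2$ is not
a proper power. So the two copies of $c_2$ have disjoint dual disks in
$M|\Pi$.

The curves $c_1$ and $c_2$ cut $T_1$ into two annuli, and each annulus is
adjacent to one of the two copies of $c_2$. Attaching $2$-handles to
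$M|\Pi$ along these annuli therefore produces a ball, in which the cocores
form a trivial tangle. The two copies of $\Pi$ are capped off to disjoint
disks in its boundary, each containing two endpoints of the tangle.
Regluing these disks exhibits $M$ as the exterior of a wrapped rational
knot, with standard pair of pants $\Pi$.
\end{proof}

It remains to check that different descriptions of $M$ as a wrapped knot
exterior give the same two tunnels.

\begin{proposition}\label{prop:same_seams}
Let $\Pi$ and $\Pi'$ be the standard pairs of pants for two descriptions
of $M$ as the exterior of a wrapped rational knot. Then $\Pi$ and $\Pi'$
have the same connecting seams.
\end{proposition}

\begin{proof}
Take $\Pi$ and $\Pi'$ to be totally geodesic, and assume that they are
distinct. Their intersection is a disjoint union of geodesics, each of
which is a seam or a loop in both surfaces.

Suppose first that one of these geodesics, $\sigma$, is connecting. By
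Proposition~\ref{prop:wrapped} it is a tunnel, so $G$ is generated by the
stabilizers of the two ends of a lift of $\sigma$. Rotation by $\pi$ about
that lift inverts every element of these stabilizers, so it descends to an
involution $h$ of $M$, with four fixed points on each boundary torus. The
involution preserves $\Pi$ and acts on it as the reflection in its seams.
On the torus where $\Pi$ has two ends, the three seams account for all
four fixed points. So the connecting seams of $\Pi$ are exactly the
connecting geodesics in the fixed set of $h$. The same is true of $\Pi'$,
and we are done.

We now show that there must be such a geodesic. Suppose not, and compare
the boundary slopes of $\Pi$ and $\Pi'$. Number the tori so that $\Pi$ has
two ends on~$T_1$.

If the slopes differ on both tori, then $\Pi\cap\Pi'$ contains the loop of
$\Pi$ based at $T_2$, together with a geodesic that has both ends at
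$T_1$. But these cross.

Suppose that the slopes agree on exactly one torus $T$, and that one of
the two surfaces has two ends on $T$. Filling $T$ along the common slope
gives a solid torus, in which that surface is capped off to a meridian
disk. The other surface is capped off to a disk or an annulus. A disk
would force the slopes to agree on the other torus. An annulus would meet
the core of the filling exactly once, whereas an annulus in a solid torus
with essential boundary curves is separating. So both surfaces have one
end on $T$. Thus $T=T_2$, and both have two ends on $T_1$. Each of the two
ends of $\Pi$ on $T_1$ then carries at least two ends of $\Pi\cap\Pi'$.
This is impossible, since $\Pi\cap\Pi'$ consists of at most one seam and
one loop of~$\Pi$.

Finally, suppose that the slopes agree on both tori, so that $\Pi$ and
$\Pi'$ are disjoint. Let $D\subset M|\Pi$ be a disk that separates the two
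strings of the tangle and meets $\Pi'$ minimally. It does meet $\Pi'$,
since it cuts $M|\Pi$ into two solid tori. An outermost arc of $D\cap\Pi'$
in $D$ is an essential arc of $\Pi'$, and it is properly homotopic into
$T_2$ or into $\Pi$. Since both surfaces are totally geodesic, the first
is impossible, and the second would give a geodesic lying in both of them.
\end{proof}

\section{Classification of tunnels}
\label{sec:classification}

If $M$ has more than one tunnel and is not a $2$-bridge link exterior,
then by Theorem~\ref{thm:seams} and
Proposition~\ref{prop:seam_is_wrapped}, each of its tunnels is a
connecting seam of a standard pair of pants. By
Propositions~\ref{prop:wrapped} and~\ref{prop:same_seams}, there are
exactly two of these. Together with Theorem~\ref{thm:2bridge}, this proves
our main result.

\begin{theorem}\label{thm:main}
Let $M$ be a compact connected orientable $3$-manifold whose boundary
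consists of two tori and whose interior has a complete hyperbolic
structure of finite volume. If $M$ is the exterior of a $2$-bridge link in
$S^3$, or of a wrapped rational knot in a solid torus, then $M$ has
exactly two tunnels up to isotopy. Otherwise $M$ has at most one.
\end{theorem}

We now specialize to links in $S^3$. As in~\cite{CMtree}, two tunnels are
\emph{equivalent} if an orientation-preserving homeomorphism of $S^3$
carries one link with its tunnel to the other. The following list is the
counterpart for hyperbolic links of the list for knots
in~\cite{CMiterated}. By Theorem~\ref{thm:main}, it is complete.

\begin{TPL}
Let $L$ be a hyperbolic link in $S^3$ of tunnel number~$1$. Exactly one of
the following holds.
\begin{enumerate}
\item[I.] $L$ has a unique tunnel up to isotopy.
\item[II.] The exterior of $L$ is that of a wrapped rational knot but not
that of a $2$-bridge link. Then $L$ has two tunnels up to isotopy, and
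they are equivalent.
\item[III.] The exterior of $L$ is that of a $2$-bridge link. Then $L$ has
two tunnels up to isotopy, the upper and lower tunnels of that link.
\end{enumerate}
\end{TPL}

Some remarks on each case follow.
\smallskip

\noindent\textsl{Case I}

In both exceptional families, some Dehn filling of one boundary torus
produces a solid torus. If that filling is meridional for $L$, then the
other component of $L$ is unknotted. If it is not, then the filled
component has a nontrivial surgery that yields a union of two solid tori.
So Case~I holds whenever neither component of $L$ has such a surgery.

The filled manifold is obtained from $B$ by attaching a $2$-handle along a
cusp curve. When it is a solid torus, the handle addition
lemma~\cite{Jaco} shows that this curve misses a meridian of $B$. So
Case~I also holds whenever $L$ has a tunnel of Hempel distance at
least~$3$.
\smallskip

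\noindent\textsl{Case II}

The involution of Proposition~\ref{prop:wrapped} preserves every slope, so
it extends over every Dehn filling. In particular, it extends to an
equivalence between the two tunnels of $L$. The most evident links with
wrapped knot exteriors are obtained by embedding the solid torus in $S^3$
in the standard way. They consist of a $2$-bridge or trivial knot together
with a circle around two of its strands.
\smallskip

\noindent\textsl{Case III}

Here $L$ need not itself be a $2$-bridge link, since twisting along an
unknotted component changes a link without changing its exterior. The two
exceptional families overlap. For example, the Whitehead link exterior
belongs to both.
\smallskip

Two tunnels of links are equivalent exactly when they have the same slope
and binary invariants~\cite[Section~16]{CMtree}. In Cases~I and~II all
tunnels of $L$ are equivalent, so these become invariants of the link.

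\begin{corollary}\label{coro:classification}
Let $L$ and $L'$ be hyperbolic links in $S^3$ with tunnels $\tau$ and
$\tau'$, and suppose that the exterior of $L$ is not that of a $2$-bridge
link. Then $L$ and $L'$ are isotopic if and only if $\tau$ and $\tau'$
have the same slope and binary invariants.
\end{corollary}

\noindent In Case~III, the unordered pair of sequences belonging to the
two tunnels is a complete invariant of the link.

It is also shown in~\cite[Section~16]{CMtree} that the trivial link and
the Hopf link are the only links with a tunnel that is preserved by an
orientation-reversing homeomorphism of $S^3$. In Cases~I and~II, an
orientation-reversing symmetry of $L$ could be composed with an
equivalence to give such a homeomorphism. This yields one last
consequence.

\begin{corollary}\label{coro:amphichiral}
If a hyperbolic link of tunnel number $1$ in $S^3$ is amphichiral, then
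its exterior is that of a $2$-bridge link.
\end{corollary}

\end{document}
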